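\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\mst}{\mathrm{mst}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}

\title{An Approximation Scheme for Euclidean A Priori TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the a priori traveling salesman problem, each of $n$ points is active independently with a known probability. A cyclic order of all the points is fixed in advance, and the active points are then visited in that order. The objective is to minimize the expected length of the resulting tour.

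We show that this problem has an approximation scheme in Euclidean space of any fixed dimension, and more generally in every metric of bounded doubling dimension $d$. The algorithm is deterministic and finds a $(1+\eps)$-approximation in time $f(\eps,d)\cdot n^{O(1)}$. To our knowledge, only constant ratios were known before, even in the plane [Shmoys and Talwar, IPCO 2008; Blauth, Neuwohner, Puhlmann, and Vygen, ISAAC 2023].
\end{abstract}

\section{Introduction}

In the \emph{a priori traveling salesman problem (a priori TSP)}, the input is a set $P$ of $n$ points in a metric space and a probability $p_v$ for each $v\in P$. A \emph{master tour} is a cyclic order of $P$. Every point $v$ is \emph{active} with probability $p_v$, independently of the others, and the salesman follows the master tour while skipping the inactive points. We seek a master tour that minimizes the expected distance traveled. Jaillet~\cite{Jai85} introduced the problem in 1985 to model a route that is reused from day to day while the set of customers changes; see also~\cite{BJO90}.\footnote{Another name for it is \emph{probabilistic TSP}. A depot is a point with $p_v=1$.}

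When all probabilities equal $1$, this is the TSP, which is NP-hard in the plane~\cite{Pap77}. The approximation schemes of Arora~\cite{Aro98} and Mitchell~\cite{Mit99} for the Euclidean TSP have since been made much faster~\cite{RS98,BG13,KNW25,MZ24} and extended to doubling metrics~\cite{BGK16,Got15}. There are also schemes when the salesman chooses which points to skip: for the $k$-TSP in $\mathbb R^d$ with $d$ fixed, van Wijland and Zhou~\cite{WZ23} achieve time $n\cdot 2^{O(1/\eps^{d-1})}\cdot(\log n)^{O(1)}$.

Much less is known when the skipped points are chosen at random. Space-filling curves give an $O(\log n)$-approximation in the plane~\cite{PB89}. Constant ratios, valid in all metrics, were found by Shmoys and Talwar~\cite{ST08} and by Garg, Gupta, Leonardi, and Sankowski~\cite{GGLS08}. The best ratios we are aware of are $3.1$ with randomization and $5.9$ without, due to Blauth, Neuwohner, Puhlmann, and Vygen~\cite{BNPV23}. These algorithms build a tour on a sample of the points and attach every other point to the nearest sampled one. Their analysis charges a round trip to each attached point that is active, and it loses a constant factor even if the tour on the sample is optimal. To our knowledge, no approximation scheme was known in the plane, even in quasi-polynomial time or with equal probabilities.

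This paper gives such a scheme. A metric has \emph{doubling dimension} at most $d$ if every ball can be covered by $2^d$ balls of half its radius. Every subset of $\mathbb R^d$ has doubling dimension $O(d)$.

\begin{theorem}\label{thm:main}
For every $\eps>0$, there is a deterministic $(1+\eps)$-approximation algorithm for the a priori TSP in metrics of doubling dimension $d$, with arbitrary probabilities, that runs in time
\[f(\eps,d)\cdot n^{O(1)}.\]
Here $f$ is a computable function and the exponent of $n$ is an absolute constant. In particular, the Euclidean a priori TSP has an efficient polynomial-time approximation scheme in every fixed dimension.
\end{theorem}

We now sketch the proof. There are two obstacles to the usual methods. The objective is not a sum over the edges of the master tour: if the probabilities are small, a point interacts with a long stretch of the order. Moreover, the optimum can be far cheaper than a spanning tree of $P$, so a spanner of $P$ is too heavy. The second obstacle is the one pointed out for the $k$-TSP in the closing remark of~\cite{WZ23}.

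First, we replace probabilities by additive \emph{masses} (Section~\ref{sec:notations}). If the total mass is bounded, then rounding and enumeration suffice; see the small-mass theorem (Theorem~\ref{thm:small}).

Otherwise, we choose a set of \emph{anchors} that the salesman can afford to visit every day. The distance from a point to the anchors is its \emph{height}. Any point can be served by a round trip from an anchor, as in~\cite{ST08}, and we treat the cost of that trip as a penalty. The main step shows that the penalty is nearly optimal for all points except those whose height is comparable to the cost of their own stretch of the optimal order. The latter points can be rounded and split into \emph{groups} of bounded size that can be ordered separately. The result is a deterministic network design problem with gadgets of bounded size, on a point set whose spanning tree costs a bounded multiple of the optimum. This is the partition theorem (Theorem~\ref{thm:partition}), which is the main new ingredient.

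Finally, we solve the network design problem; see the dynamic programming theorem (Theorem~\ref{thm:DP}). Here we follow Klein's framework~\cite{Kle08}: build a light spanner, contract a cheap part of it, and run a dynamic program on a graph of bounded treewidth. The contraction adapts the removal of dense balls from~\cite{BGK16,BG13}.

\section{Notations}\label{sec:notations}

We write $|uv|$ for the distance between $u$ and $v$, and $B(v,r)\subseteq P$ for the closed ball. For a graph $H$ on points of $P$, let $w(H)$ be its total edge length. For $Y\subseteq P$, let $\mst(Y)$ be the length of a minimum spanning tree. Let $\opt$ be the cost of an optimal master tour.

We assume $n\ge2$, $p_v>0$, and $\eps\le 1/10$, and we prove the ratio $1+O(\eps)$. The $O(\cdot)$ notation hides only absolute constants. A quantity is \emph{bounded} if it is at most a computable function of $\eps$ and $d$. An algorithm is \emph{efficient} if its running time has the form in Theorem~\ref{thm:main}. Arithmetic on reals, including $\exp$, $\log$, and rounding, takes unit time.

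\begin{fact}[packing]\label{fact:packing}
For $0<r\le R$, a ball of radius $R$ contains at most $(4R/r)^d$ points with pairwise distances at least $r$.
\end{fact}

\paragraph{Nets.}
Order $P$ so that each point is a farthest one from its predecessors~\cite{Gon85}. Let $\rad(v)$ be the distance from $v$ to its predecessors, which is $\infty$ for the first point. Let $N(r):=\{v:\rad(v)\ge r\}$. The points of $N(r)$ are pairwise at least $r$ apart, and every point of $P$ is at distance less than $r$ from $N(r)$. An edge $uv$ is \emph{$\kappa$-tame} if $|uv|\le\kappa\min\{\rad(u),\rad(v)\}$. This is a form of the net-respecting edges of~\cite{BGK16}.

\paragraph{Masses.}
Multiply all probabilities by $1-\eps$. This amounts to deleting each active point with probability $\eps$. The deletion never lengthens a tour, and each edge survives it with probability $(1-\eps)^2$. So the cost of every master tour changes by a factor in $[(1-\eps)^2,1]$, and we may assume $p_v<1$. The \emph{mass} of $v$ is $\mu_v:=-\ln(1-p_v)$. Let $M:=\sum_v\mu_v$.

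\begin{definition}[routes, stops, legs]
An \emph{item} is a pair $(v,m)$ of a point $v\in P$ and a mass $m\in(0,\infty]$. It is active with probability $1-e^{-m}$, independently of all other items. An item of mass $\infty$ is a \emph{stop}. A \emph{route} is a cyclic sequence of items, and its \emph{cost} is the expected length of the closed walk through its active items. A \emph{leg} is a sequence of items whose first and last items, and no others, are stops. Its cost is the expected length of the path through its active items, and its mass is the total mass of its inner items.
\end{definition}

A master tour is a route with one item $(v,\mu_v)$ for each $v$. The cost of a route that has a stop is the sum of the costs of its legs. Costs can be evaluated in polynomial time, by summing over all pairs of items the probability that they are consecutive active items times their distance. The next fact follows from the triangle inequality and $1-e^{-m}\le\min\{m,1\}$.

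\begin{fact}\label{fact:basic}
\begin{enumerate}
\item[(a)] Deleting an item does not increase the cost. Cutting an item into consecutive items at the same point, with the same total mass, does not change the cost.
\item[(b)] Moving an item of mass $m$ from $v$ to $u$ changes the cost by at most $2|uv|\min\{m,1\}$.
\item[(c)] Inserting an item $(v,m)$ right after a stop at $a$ increases the cost by at most $2m|va|$.
\end{enumerate}
\end{fact}

Nothing is gained by spreading the mass of a point over several positions. A related reduction to many copies of low probability is used in~\cite{BNPV23}.

\begin{lemma}[merging]\label{lem:merge}
Consider items of finite masses $m_1,\dots,m_k$ at the same point, and let $m:=\sum_i m_i$. Pick $j$ with probability $m_j/m$, give the $j$-th item mass $m$, and delete the other $k-1$ items. The expected cost of the route does not increase. This remains true if some of the $k$ items lie outside the route and are never visited.
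\end{lemma}

\begin{proof}
Give item $i$ an exponential clock of rate $m_i$, and let it be active if the clock rings before time $1$. The first clock to ring is the $j$-th with probability $m_j/m$. The time at which it rings is exponential of rate $m$ and is independent of $j$. Use this $j$ and this time for the merged item. Then the active items of the new route form a subsequence of those of the old route.
\end{proof}

\paragraph{The optimal tour as a circle.}
Lay out an optimal master tour on a circle of length $M$, giving each $v$ an arc of length $\mu_v$. Let $\gamma(s)$ be the point that owns position $s$. Draw a Poisson process of rate $1$ on the circle, and call its points \emph{arrivals}. Declaring $v$ active when its arc contains an arrival gives the correct distribution. Let
\[\varphi(s):=\int_0^M e^{-x}\,|\gamma(s)\gamma(s+x)|\,dx.\]
This is the expected distance from $\gamma(s)$ to the owner of the first arrival after $s$, counted as $0$ if there is none. The length of the tour is the sum, over all arrivals, of the distance to the next arrival. Therefore
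\begin{equation}\label{eq:circle}
\opt=\int_0^M\varphi(s)\,ds\ \ge\ e^{-M}\sum_{u,v\in P}\mu_u\mu_v|uv|.
\end{equation}

\section{Instances of Small Mass}

\begin{theorem}[small-mass theorem]\label{thm:small}
If $M\le e^{2/\eps}$, then a master tour of cost at most $(1+O(\eps))\,\opt$ can be computed efficiently.
\end{theorem}

\begin{proof}
Choose $o\in P$ to minimize $\Gamma:=\sum_v\mu_v|vo|$. Let $R:=\Gamma/M$ and $\xi:=\eps\exp(-e^{2/\eps})$. By~\eqref{eq:circle}, $\opt\ge e^{-M}M\Gamma$, so $\xi M\Gamma\le\eps\cdot\opt$. Call $v$ \emph{remote} if $|vo|>R/\xi$. The remote points have total mass at most $\xi M$.

Consider an outcome in which some remote point is active, and let $x$ be an active point farthest from $o$. If $x$ is the only active point, every master tour yields length $0$. Otherwise, every master tour yields a length within $2\sum_y|yo|$ of $2|xo|$, where $y$ ranges over the other active points. A given $y$ is active together with a remote point other than $y$ with probability at most $\mu_y\xi M$. Hence, for any two master tours, the contributions of these outcomes to the cost differ by at most $4\xi M\Gamma$. The other outcomes contribute the cost of the order induced on the non-remote points, times a fixed probability. So it suffices to order the non-remote points with additive error $O(\xi M\Gamma)$, and to insert the remote points anywhere.

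Move each non-remote point to its nearest point in $N(\xi R)$. This affects the length only when two or more points are active. So it changes the cost of any order by at most $\sum_v 2\xi R\,\mu_vM=2\xi M\Gamma$. By Fact~\ref{fact:packing}, at most $(8/\xi^2)^d$ locations are occupied. By Lemma~\ref{lem:merge}, some optimal order of the moved points keeps the points at each location together. We try all orders of the locations.
\end{proof}

\section{Partitioning Into Groups}

\begin{definition}[grouped instance]
A \emph{grouped instance} consists of
\begin{itemize}
\item a nonempty set $A\subseteq P$ of \emph{anchors};
\item a set of \emph{sites} in $P\setminus A$, each site $x$ having a mass $\mu(x)$;
\item disjoint sets of sites, called \emph{groups}, each group $g$ having a set $T_g\subseteq P$ of \emph{terminals}.
\end{itemize}
The \emph{height} $h(v)$ of a point is its distance to $A$. The \emph{penalty} of a site $x$ is $2\mu(x)h(x)$. Let $Y:=A\cup\bigcup_gT_g$. The \emph{weight} of the instance is $W:=\mst(Y)+\sum_g\diam(T_g)$. The instance is \emph{$\kappa$-small} if each group has at most $\kappa$ sites and at most $\kappa$ terminals, and any two terminals of the same group form a $\kappa$-tame edge.
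\end{definition}

\begin{definition}[plan]
A \emph{plan} is a connected multigraph on points of $P$, possibly with loops, that contains $A$ and has even degrees. Each of its edges is one of the following:
\begin{itemize}
\item a \emph{plain edge}, whose cost is its length;
\item a leg between terminals of some group $g$, whose inner items are $(x,\mu(x))$ for one or more sites $x\in g$.
\end{itemize}
Each site may occur at most once as an inner item. The cost of the plan is the cost of its edges plus the penalties of the sites that do not occur.
\end{definition}

\begin{theorem}[partition theorem]\label{thm:partition}
If $M>e^{2/\eps}$, one can efficiently compute a $\kappa$-small grouped instance, for a bounded $\kappa$, with the following properties.
\begin{enumerate}
\item[(i)] Some plan has cost at most $(1+O(\eps))\,\opt$.
\item[(ii)] Any plan of cost $c$ can be converted in polynomial time into a master tour of cost at most $c+2\eps\cdot\opt$.
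\item[(iii)] The weight satisfies $W\le\kappa\cdot\opt$.
\end{enumerate}
\end{theorem}

The proof occupies this section. We use the parameters
\[K:=1/\eps,\qquad \eta:=\eps e^{-2K},\qquad \Lambda:=2/\eta^2,\qquad \Delta:=\bigl(4\Lambda(\Lambda+1)/\eta\bigr)^d,\qquad \theta:=\eta^2/\Delta.\]
Note that $M>e^{2K}>2K$.

\subsection{Construction}

\paragraph{Anchors.}
Let $r(v)$ be the smallest radius for which $B(v,r(v))$ has mass at least $K$. In the manner of Mettu and Plaxton~\cite{MP03}, scan the points by non-decreasing $r(v)$, and make $v$ an anchor unless an earlier anchor lies within distance $K\,r(v)$. Then $h(v)\le K\,r(v)$ for all $v$, and distinct anchors satisfy
\begin{equation}\label{eq:anchors}
|aa'|>K\max\{r(a),r(a')\}.
\end{equation}
In particular, the balls $B(a,r(a))$ for $a\in A$ are disjoint. Let $\Pi:=\sum_v\mu_vh(v)$.

\begin{lemma}\label{lem:Pi}
We have $\sum_v\mu_vr(v)\le\eps e^{2K}\opt$. Consequently, $\eta\Pi\le\eps\cdot\opt$.
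\end{lemma}

\begin{proof}
Let $\gamma(s)=v$. The points at distance less than $r(v)$ from $v$ have mass less than $K$. So the offsets $x\in[0,2K]$ with $|\gamma(s)\gamma(s+x)|\ge r(v)$ have measure at least $K$, and $\varphi(s)\ge Ke^{-2K}r(v)$. Integrating over $s$ gives the first claim. The second follows from $h(v)\le K\,r(v)$.
\end{proof}

\paragraph{Sites.}
Scan $P\setminus A$ in any order. If an existing site lies within distance $\eta h(v)$ of the current point $v$, assign $v$ to that site. Otherwise, make $v$ a site and assign it to itself. Let $\mu(x)$ be the total mass assigned to $x$. Distinct sites satisfy
\begin{equation}\label{eq:sites}
|xy|>\eta\min\{h(x),h(y)\}.
\end{equation}
If $v$ is assigned to $x$, then $h(x)\le 2h(v)$. So the penalties of all sites sum to at most $4\Pi$.

A site is \emph{heavy} if $\mu(x)\ge\theta$, and \emph{light} otherwise. Two sites are \emph{related} if
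\[|xy|\le\Lambda\min\{h(x),h(y)\}.\]
The heights of related sites differ by a factor of at most $\Lambda+1$. By~\eqref{eq:sites}, the sites related to $x$ are therefore pairwise at least $\eta h(x)/(\Lambda+1)$ apart. They lie in $B(x,\Lambda h(x))$, so there are at most $\Delta$ of them, counting $x$.

\paragraph{Groups.}
We form the groups by shifting over scales~\cite{Bak94} and then growing balls~\cite{Awe85}.

\begin{lemma}\label{lem:groups}
One can efficiently partition the heavy sites into groups and a set of \emph{discarded} sites so that
\begin{enumerate}
\item[(a)] the penalties of the discarded sites sum to at most $8\eta\Pi$;
\item[(b)] sites in different groups are not related;
\item[(c)] each group has bounded size and is connected in the graph of related pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the level of $x$ be $\lfloor\log_{\Lambda+1}h(x)\rfloor$. The levels of related sites differ by at most $1$. Let $q:=\lceil1/\eta\rceil$, and discard the residue class of levels modulo $q$ that has the least total penalty. This costs at most $4\eta\Pi$.

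Consider the graph of related pairs on the remaining heavy sites. In each component, the heights lie in an interval $[h_0,(\Lambda+1)^qh_0]$. By~\eqref{eq:sites} and Fact~\ref{fact:packing}, at most $(C(k+1))^d$ sites lie within $k$ hops of any site, where $C:=4\Lambda(\Lambda+1)^q/\eta$.

Repeat the following until no site remains. Take a remaining site $x$ of largest penalty. Let $S_k$ be the set of sites within $k$ hops of $x$ in the remaining graph. Choose the smallest $k\ge0$ such that the penalty of $S_{k+1}\setminus S_k$ is at most $\eta$ times that of $S_k$. Make $S_k$ a group, discard $S_{k+1}\setminus S_k$, and delete both sets from the graph.

The ratio between the penalty of $S_k$ and that of $x$ is at least $(1+\eta)^k$ and at most $(C(k+1))^d$. Hence $k$ is bounded, and so is $|S_k|$. The sites discarded in this phase have total penalty at most $4\eta\Pi$. No site of $S_k$ is related to a site that remains afterwards.
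\end{proof}

\paragraph{Terminals.}
For a group $g$, let $h_g$ be the least height of its sites, and let
\[T_g:=\{t\in N(\eta^2h_g): |tx|\le2\Lambda h(x)\text{ for some }x\in g\}.\]
By Lemma~\ref{lem:groups}(c), all sites and terminals of $g$ lie within a bounded multiple of $h_g$ from one another. So $|T_g|$ is bounded by Fact~\ref{fact:packing}, and the instance is $\kappa$-small for a bounded $\kappa$.

\subsection{Analysis}

We first add stops to the optimal master tour. This cuts it into legs whose costs are independent of one another.

\begin{lemma}\label{lem:stops}
There is a random route $\mathcal R$, obtained from the optimal master tour by cutting items and adding stops, such that
\begin{enumerate}
\item[(a)] there is a stop at every anchor, and every leg has mass at most $4K$;
\item[(b)] $\E[\cost(\mathcal R)]\le(1+O(\eps))\,\opt$;
\item[(c)] the expected sum of the heights of the stops is at most $\Pi$.
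\end{enumerate}
\end{lemma}

\begin{proof}
We use two families of subsets of the circle. The first is a partition into $\lfloor M/K\rfloor$ equal arcs, each of length in $[K,2K]$. The second consists of the sets $I_a:=\gamma^{-1}(B(a,r(a)))$ for $a\in A$. Every set has measure at least $K$, and every position lies in at most two sets. For each set $I$, pick a uniformly random position $s_I\in I$, and add a stop at that position, located at the point $\gamma(s_I)$. For every nonnegative function $\psi$ on the circle,
\begin{equation}\label{eq:average}
\E\sum_I\psi(s_I)\le2\eps\int_0^M\psi(s)\,ds.
\end{equation}

Suppose that there is at least one arrival. Serve each stop by a round trip from the first arrival after it; the actual walk is a shortcut of this one. By~\eqref{eq:circle} and~\eqref{eq:average}, these outcomes add at most $\E\sum_I2\varphi(s_I)\le4\eps\cdot\opt$ to the cost.

With probability $e^{-M}$ there is no arrival. The walk through the stops then has length at most $2\sum_I|\gamma(s_I)u|$ for every $u\in P$. Average over $u$ with weights $\mu_u/M$. By~\eqref{eq:average} and~\eqref{eq:circle}, this outcome adds at most
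\[e^{-M}\,\frac{4\eps}{M}\sum_{u,v}\mu_u\mu_v|uv|\le4\eps\cdot\opt.\]

Finally, move the stop of each $I_a$ to $a$, and let $\mathcal R$ be the result. Property (a) holds, and (c) follows from~\eqref{eq:average}. By Fact~\ref{fact:basic}(b),
\[\E[\cost(\mathcal R)]\le(1+8\eps)\,\opt+2\sum_{a\in A}r(a).\]
If $|A|\ge2$, then every closed walk through $A$ has length at least $K\sum_ar(a)$ by~\eqref{eq:anchors}. Hence $\sum_ar(a)\le\eps\,\E[\cost(\mathcal R)]$. If $A=\{a\}$, then $a$ minimizes $r(\cdot)$, so Lemma~\ref{lem:Pi} gives $r(a)\le\eps e^{2K}\opt/M\le\eps\cdot\opt$. In both cases (b) follows.
\end{proof}

The next lemma is the key step. It says that a leg needs to keep only sites of comparable heights that are close to one another. When an item $(x,m)$ is removed from a leg, we \emph{charge} it $2m\,h(x)$, which is its share of the penalty of $x$.

\begin{lemma}[trimming]\label{lem:trim}
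Consider a leg from $a$ to $b$ of cost $c$ and mass at most $4K$. Suppose that its inner items are at sites, with total mass at most $\mu(x)$ at each site $x$. One can remove inner items so that
\begin{enumerate}
\item[(a)] the remaining sites are heavy and pairwise related;
\item[(b)] each remaining site $x$ satisfies $|xa|\le\Lambda h(x)$, $|xb|\le\Lambda h(x)$, and $h(x)\le c/\eta+h(a)$;
\item[(c)] the new cost of the leg plus all charges is at most $(1+O(\eps))\,c+O(\eta)\,h(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $|ab|\le c$. We remove items in three rounds.

\emph{Round 1: far items.} Remove the items $(x_i,m_i)$ with $|x_ia|>c/\eta$. Let $m$ be their total mass, and let $c'$ be the cost of the leg without them. If one of them is active, the path is longer than $c/\eta$. Hence $1-e^{-m}\le\eta$, and so $m\le2\eta$. (If $c=0$, there are no far items.)

Let $E_i$ be the event that item $i$ is the only active far item. Then
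\[\Pr[E_i]=(e^{m_i}-1)e^{-m}\ge(1-\eta)m_i\qquad\text{and}\qquad\sum_i\Pr[E_i]\le\eta.\]
On $E_i$, the path has length at least $|ax_i|+|x_ib|\ge2|x_ia|-c$. With probability at least $1-\eta$ no far item is active, and then the conditional expected length is $c'$. Therefore
\[c\ \ge\ (1-\eta)\Bigl(c'+2\sum_im_i|x_ia|\Bigr)-\eta c.\]
Since $h(x_i)\le|x_ia|+h(a)$, we obtain
\[c'+2\sum_im_ih(x_i)\le(1+3\eta)\,c+4\eta\,h(a).\]

\emph{Round 2: low items.} Remove the items at sites with $h(x)<\eta c$. They are charged at most $2\cdot4K\cdot\eta c\le8\eps c$ in total.

Every remaining site now satisfies $|xa|\le c/\eta$ and $c\le h(x)/\eta$. So its distance to $a$, to $b$, and to any other remaining site is at most $2c/\eta\le\Lambda h(x)$. Moreover, $h(x)\le|xa|+h(a)\le c/\eta+h(a)$. This gives (b) and shows that the remaining sites are pairwise related. In particular, there are at most $\Delta$ of them.

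\emph{Round 3: light items.} Remove the items at light sites. They are charged at most
\[2\Delta\theta\,\bigl(c/\eta+h(a)\bigr)=2\eta c+2\eta^2h(a).\]
Rounds 2 and 3 do not increase the cost of the leg, so (c) follows.
\end{proof}

\begin{proof}[Proof of the partition theorem (Theorem~\ref{thm:partition})]
(i) Start from the route $\mathcal R$ of Lemma~\ref{lem:stops}. Delete its items of finite mass at anchors. Move every other item of finite mass to the site to which its point is assigned. The cost grows by at most $2\eta\Pi$, and the total mass at each site $x$ is now $\mu(x)$.

Apply Lemma~\ref{lem:trim} to every leg. Then remove all items at discarded sites, for a total charge of at most $8\eta\Pi$. By Lemmas~\ref{lem:trim}(a) and~\ref{lem:groups}(b), the items left in any one leg belong to a single group.

Consider a leg from $a$ to $b$ whose cost before trimming was $c$. If it has no inner item left, it is a plain edge. Otherwise, let $x$ be one of its sites and let $g$ be the group of $x$. Let $a'$ and $b'$ be the points of $N(\eta^2h_g)$ nearest to $a$ and $b$. By Lemma~\ref{lem:trim}(b), both are terminals of $g$. Replace the leg by the plain edge $aa'$, a leg from $a'$ to $b'$ with the same inner items, and the plain edge $b'b$. This adds at most
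\[4\eta^2h_g\le4\eta^2h(x)\le4\eta c+4\eta^2h(a).\]

Each stop of $\mathcal R$ begins exactly one leg. Summing over the legs and using Lemmas~\ref{lem:stops} and~\ref{lem:Pi}, the expected value of the cost plus all charges is at most
\[(1+O(\eps))\,\opt+O(\eta)\,\Pi\le(1+O(\eps))\,\opt.\]

A site may still be split into several items. For each site in turn, apply Lemma~\ref{lem:merge} to all of its items, including the removed ones. The expected cost does not increase. The expected charge is unchanged, because it is linear in the mass. Now every site either occurs once with its whole mass, in a leg between terminals of its group, or is charged exactly its penalty. The route is closed and has a stop at every anchor, so it forms a plan. Some outcome of the random choices gives the bound in (i).

(ii) Follow an Euler circuit of the plan and put a stop at each visit to a vertex. A leg has the same cost in both directions, so the cost of this route is the cost of the edges of the plan. Insert each missing site right after a stop at its nearest anchor. By Fact~\ref{fact:basic}(c), this costs at most its penalty. Insert each item $(a,\mu_a)$ with $a\in A$ right after a stop at $a$, at no cost. Cut the item of each site into the items of the points assigned to it, and move these back to their points. This costs at most $2\eta\Pi\le2\eps\cdot\opt$. Deleting all stops leaves a master tour.

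(iii) By Lemma~\ref{lem:stops}, $\mst(A)=O(\opt)$. A group $g$ has a bounded number of terminals, each within a bounded multiple of $h_g$ from an anchor and from the other terminals. So $W-\mst(A)$ is at most a bounded multiple of $\sum_gh_g$. Every group contains a heavy site of height $h_g$, so $\sum_gh_g\le2\Pi/\theta$. By Lemma~\ref{lem:Pi}, this is a bounded multiple of $\opt$. Enlarging $\kappa$ gives (iii).
\end{proof}

\section{Dynamic Programming}

\begin{theorem}[dynamic programming theorem]\label{thm:DP}
Let $\kappa$ be bounded. Given a $\kappa$-small grouped instance of weight $W$ whose cheapest plan has cost $c^*$, one can efficiently compute a plan of cost at most $(1+O(\eps))\,c^*+O(\eps)\,W/\kappa$.
\end{theorem}

We prove this in three steps: a spanner, a contraction, and the dynamic program itself.

\subsection{Preliminaries: Spanners and Ladders}

\begin{theorem}[{\cite{Got15,BLW19}}]\label{thm:spanner}
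For every $Y\subseteq P$, one can efficiently compute a graph on $Y$ in which any $u,v\in Y$ are joined by a path of length at most $(1+\eps)|uv|$, and whose total length is a bounded multiple of $\mst(Y)$.
\end{theorem}

For $v\in P$ and $j\in\mathbb Z$, let $v_j$ be the point of $N(2^j)$ nearest to $v$, with ties broken in a fixed order. For small $j$ we have $v_j=v$. The \emph{ladder} of $v$ up to level $\ell$ is the walk $v,\dots,v_{\ell-1},v_\ell$. Since $|v_jv_{j+1}|<3\cdot2^j$, its edges are $3$-tame and its length is less than $3\cdot2^\ell$. It has at most $n$ edges, because $N(2^j)$ takes at most $n$ values.

\begin{lemma}\label{lem:graph}
For the instance in Theorem~\ref{thm:DP}, one can efficiently compute a graph $G$ on $P$ such that
\begin{enumerate}
\item[(a)] any $u,v\in Y$ are joined in $G$ by a path of length at most $(1+O(\eps))|uv|$;
\item[(b)] every $T_g$ is a clique in $G$;
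\item[(c)] for a bounded $\kappa'$, all edges of $G$ are $\kappa'$-tame and $w(G)\le\kappa'W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the graph of Theorem~\ref{thm:spanner}. For each edge $uv$, choose $\ell$ with $2^\ell\le\eps|uv|<2^{\ell+1}$. Replace $uv$ by the ladders of $u$ and $v$ up to level $\ell$ and the edge $u_\ell v_\ell$. That edge is $(2/\eps+2)$-tame, and the new walk has length at most $(1+8\eps)|uv|$. Then add the cliques. Their edges are $\kappa$-tame and have total length at most $\kappa^2W$.
\end{proof}

\subsection{Contraction to Bounded Treewidth}

For a partition $\PP$ of the vertices of $G$, let $G/\PP$ be the graph obtained by identifying the vertices in each class.

\begin{lemma}[contraction]\label{lem:contract}
Let $0<\delta<1$, and let $\kappa$ and $1/\delta$ be bounded. Given a graph $G$ on $P$ with $\kappa$-tame edges, one can efficiently compute a partition $\PP$ of $P$ such that $G/\PP$ has bounded treewidth and $\sum_{C\in\PP}\mst(C)=O(\delta)\,w(G)$.
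\end{lemma}

For a graph $H$, let $\load_H(x,s)$ be the total length of the edges with both endpoints in $B(x,s)$. The \emph{boundary} of a ball is the set of its vertices that have a neighbor outside it. We say that $H$ is \emph{$\lambda$-sparse} if $\load_H(x,s)\le\lambda s$ for all $x\in P$ and $s>0$.

\begin{fact}\label{fact:cut}
Let $H$ have $\kappa$-tame edges, and suppose that $\load_H(x,3s)\le\lambda s$. Then, for some $\rho\in[s,2s]$, the boundary of $B(x,\rho)$ has at most $(8\kappa)^d+\lambda$ vertices.
\end{fact}

\begin{proof}
The endpoints of edges longer than $s$ belong to $N(s/\kappa)$, so at most $(8\kappa)^d$ of them lie in $B(x,2s)$. Choose $\rho$ uniformly at random. An edge $uv$ of length at most $s$ leaves $B(x,\rho)$ with probability at most $|uv|/s$, and only if it lies in $B(x,3s)$. So the expected number of such edges is at most $\lambda$.
\end{proof}

\begin{fact}\label{fact:tw}
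If $\kappa$ and $\lambda$ are bounded, then a $\lambda$-sparse graph with $\kappa$-tame edges has bounded treewidth.
\end{fact}

\begin{proof}
Let $\alpha:=2^{-2d-1}$, and let $S$ be any set of vertices. We claim that deleting a bounded number of vertices leaves at most $(1-\alpha)|S|$ vertices of $S$ in each component. If $|S|\le1/\alpha$, delete $S$. Otherwise, let $B(x,s)$ be a ball of least radius that contains at least $\alpha|S|$ vertices of $S$. Then $s>0$. The ball $B(x,2s)$ is covered by $2^{2d}$ balls of radius $s/2$, so it contains at most $|S|/2$ vertices of $S$. Deleting the boundary given by Fact~\ref{fact:cut} proves the claim.

Apply the claim $O(1/\alpha)$ times, each time to the part of $S$ in the component that contains the most of it. We obtain a set of bounded size whose deletion leaves at most $|S|/2$ vertices of $S$ in each component. If every set $S$ has such a separator of size at most $k$, then the treewidth is $O(k)$; see~\cite[Section~7.6]{CFK15}.
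\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
We may assume $w(G)>0$. Let $s_0:=\delta w(G)/n^2$, and identify each point with its nearest point in $N(s_0)$. This will add at most $ns_0\le\delta w(G)$ to the spanning trees of the classes. It yields a simple graph on $N(s_0)$ of length at most $2w(G)$. An edge that is moved had length less than $\kappa s_0$, so all edges are now $(\kappa+2)$-tame. We enlarge $\kappa$ accordingly, and so that $\kappa\ge6$.

For a partition $\PP$, let $\sigma(\PP)$ be the sum over its classes $C$ of the least length of a connected graph on points of $P$ that contains $C$. Then $\sum_C\mst(C)\le2\sigma(\PP)$. We give a recursive procedure whose input is a graph $H$ on $N(s_0)$ with $\kappa$-tame edges. It returns a partition $\PP$ of $N(s_0)$ such that $\sigma(\PP)\le\delta w(H)$ and $H/\PP$ has bounded treewidth.

Let $\tau\ge1$ be a bounded parameter, fixed below. Call $B(x,s)$ \emph{dense} if $s$ is a power of $2$ and $\load_H(x,s)>\tau s$. If no ball is dense, then $H$ is $2\tau$-sparse, and we return the partition into singletons. Otherwise, let $B(x,s)$ be a dense ball with least $s$.

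\emph{Cutting out the ball.} Cover $B(x,3s)$ by $2^{4d}$ balls of radius at most $s/4$. Each edge of length at most $s/4$ in $B(x,3s)$ lies in one of the concentric balls of radius $s/2$, and these are not dense. The longer edges in $B(x,3s)$ join points of $N(s/(4\kappa))$, so there are at most $(48\kappa)^{2d}$ of them. Hence
\[\load_H(x,3s)\le\lambda s,\qquad\text{where }\lambda:=2^{4d}\tau+6(48\kappa)^{2d}.\]
Take $\rho$ from Fact~\ref{fact:cut}. Let $J$ be the subgraph induced by $B(x,\rho)$, and let $X$ be the boundary of this ball. Then $\tau s<w(J)\le\lambda s$. The graph $J$ is $2\lambda$-sparse: for radii up to $s/2$ this follows from the minimality of $s$, and for larger radii from $w(J)\le\lambda s$.

\emph{Connecting the boundary.} Let $Z$ consist of the ladders of the vertices of $X$ up to level $\log_2s$, together with a path through their last vertices. This is a connected graph that contains $X$, and it is empty if $X$ is. Its vertices lie in $N(s_0)\cap B(x,3s)$ and its edges are $6$-tame.

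Let $\zeta$ be the largest power of $2$ that is at most $\delta/(12\cdot2^{4d})$. The part of each ladder up to level $\log_2(\zeta s)$ has length less than $3\zeta s$. All other edges of $Z$ join points of $N(\zeta s)\cap B(x,3s)$. Hence
\[w(Z)\le\Bigl(3\zeta\bigl((8\kappa)^d+\lambda\bigr)+6(12/\zeta)^{2d}\Bigr)s.\]
Inside the parentheses, the coefficient of $\tau$ is at most $\delta/4$, and the other terms do not depend on $\tau$. We fix $\tau$ so that they sum to at most $\delta\tau/4$. Then $w(Z)\le\delta\tau s/2\le\delta w(J)/2$.

\emph{Recursion.} Obtain $H'$ from $H$ by deleting the edges of $J$ and adding those of $Z$. Let $\PP'$ be the partition returned for $H'$. Merge all classes of $\PP'$ that meet $Z$ into one. Then take each vertex of $J$ that is not in $X$ out of its class and make it a singleton. Return the resulting partition $\PP$. We have
\[\sigma(\PP)\le\sigma(\PP')+w(Z)\le\delta\bigl(w(H)-w(J)+w(Z)\bigr)+w(Z)\le\delta w(H).\]

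The graph $H/\PP$ is the union of two graphs that share at most one vertex, namely the class containing $X$. The first is $J$ with the vertices of $X$ identified. Its treewidth exceeds that of $J$ by at most $1$, so it is bounded by Fact~\ref{fact:tw}. The second is formed by the edges of $H$ outside $J$. It is a minor of $H'/\PP'$, because the image of $Z$ in $H'/\PP'$ is connected. The treewidth of such a union is at most the larger of the two treewidths, so the bound does not grow during the recursion.

\emph{Running time.} A dense ball contains two points of $N(s_0)$, so $s_0/2\le s\le w(H)$. Thus only $O(\log(n/\delta))$ radii need to be tested. The radius $\rho$ is found by trying $s$ and all distances from $x$ in $[s,2s]$. Each call decreases $w(H)$ by at least $w(J)/2\ge s_0/4$, so there are $O(n^2/\delta)$ calls.
\end{proof}

\subsection{Algorithm and Proof of Theorem~\ref{thm:DP}}

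\subsubsection{Construction}

Compute $G$ by Lemma~\ref{lem:graph}. Apply Lemma~\ref{lem:contract} to $G$ with $\delta:=\eps/(\kappa\kappa')$, and let $\PP$ be the resulting partition.

A \emph{contracted plan} consists of at most two copies of each edge of $G$, and of legs as in a plan. We require that their image after identifying each class of $\PP$ is connected, has even degrees, and contains every class that has an anchor. The cost is defined as for plans, with the original distances. We compute a cheapest contracted plan as follows.

Find a tree decomposition of $G/\PP$ of bounded width~\cite{Bod96}. Fix a class that contains an anchor, and add it to every bag. Assign each edge of $G$ to a bag that contains its image. Assign each group $g$ to a bag that contains the image of $T_g$; there is one because $T_g$ is a clique. An edge has three \emph{options}, namely $0$, $1$, or $2$ copies. An option for a group is a set of legs on its sites and terminals, and its cost includes the penalties of the sites of the group that it omits. The number of options is bounded because the instance is $\kappa$-small. Sites that belong to no group pay a fixed penalty.

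Process the decomposition bottom-up. The state of a partial solution records
\begin{itemize}
\item which classes of the current bag are incident to a chosen edge or leg;
\item the parities of their degrees;
\item their partition into connected components.
\end{itemize}
For each state we keep a cheapest partial solution. Choosing an option, or combining two subtrees, adds the costs and the parities and joins the partitions. A class may leave the bag in two cases only: it is not incident to anything and has no anchor, or it has even degree and is connected to a class that stays in the bag. At the root, all classes except the fixed one leave. The solutions that survive are exactly the contracted plans. The number of states per bag is bounded, so the computation is efficient.

Finally, we turn the cheapest contracted plan into a plan. For each class in its image, take a minimum spanning tree of that class. The class contains an even number of vertices of odd degree, so some set of tree edges has odd degree at exactly these vertices. Add the edges of this set once and the other tree edges twice, all as plain edges. The result is connected, has even degrees, and contains $A$.

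\subsubsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:DP}]
Take an Euler circuit of a plan of cost $c^*$. Its vertices outside $Y$ are incident to plain edges only, so we can shortcut them. Replace each plain edge by a path in $G$ as in Lemma~\ref{lem:graph}(a). While some edge of $G$ is used more than twice, delete two copies of it. Identifying vertices preserves connectivity and even degrees. So we obtain a contracted plan of cost at most $(1+O(\eps))\,c^*$, and the dynamic program finds one that is no more expensive. The last step of the construction adds at most
\[2\sum_{C\in\PP}\mst(C)=O(\delta)\,w(G)=O(\eps)\,W/\kappa.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $M\le e^{2/\eps}$, apply Theorem~\ref{thm:small}. Otherwise, apply Theorem~\ref{thm:partition} and then Theorem~\ref{thm:DP}. Since $c^*\le(1+O(\eps))\,\opt$ and $W\le\kappa\cdot\opt$, we get a plan of cost at most $(1+O(\eps))\,\opt$. By Theorem~\ref{thm:partition}(ii), it yields a master tour of cost at most $(1+O(\eps))\,\opt$. Dividing $\eps$ by an absolute constant gives the ratio $1+\eps$.
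\end{proof}

\begin{remark}
The theorem also applies to the counterpart of the $k$-TSP in which the $k$ visited points form a uniformly random subset, provided that $k\ge\eps^{-2}$. Let $c_k$ be the expected length of a fixed master tour on such a subset. Deleting random points shows that $c_k\le c_{k'}\le\frac{k'(k'-1)}{k(k-1)}\,c_k$ for $2\le k\le k'$. With $p_v=k/n$, the cost of the master tour is $\E[c_X]$ for a binomial variable $X$ of mean $k$. Since $\E\,|X(X-1)-k(k-1)|=O(k^{3/2})$, this cost is $(1\pm O(k^{-1/2}))\,c_k$.
\end{remark}

\begin{remark}
We have not optimized the running time. For fixed $d$, the function $f$ given by our proof is triply exponential in $1/\eps$. We do not know whether the near-linear time and the dependence $2^{O(1/\eps^{d-1})}$ achieved for the Euclidean TSP~\cite{KNW25,MZ24} and $k$-TSP~\cite{WZ23} are possible for the a priori TSP.
\end{remark}

\end{document}
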